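\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\par\smallskip}

\begin{document}

\title[Rigid structures on $K$-trivial manifolds]{Rigid geometric structures on $K$-trivial manifolds: sharp bounds, counterexamples and affine connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

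\begin{abstract}
Let $X$ be a compact complex $n$-fold with trivial canonical bundle and finite fundamental group. Biswas, Cao, Dumitrescu and Guenancia conjectured that $X$ carries no rigid holomorphic geometric structure of affine type. They proved it when $n\le3$, when $X$ is Fujiki, and when the algebraic dimension $a(X)$ is at most one. We show that such a structure forces $2\le a(X)\le\binom{n-a(X)}2$, and that both bounds are attained for every value of $n-a(X)\ge3$. So the conjecture is true for $n\le4$ and false for every $n\ge5$. For holomorphic affine connections we prove it in all dimensions. Finally, we note that recent progress in the K\"ahler MMP extends their decomposition theorem to all Fujiki manifolds with $c_1=0$, and we show that structures of affine type on these manifolds are locally homogeneous everywhere.
\end{abstract}

\maketitle

\section{Introduction}

Gromov's rigid geometric structures \cite{Gr,DG} are those whose local automorphisms are determined by a jet of finite order. Affine connections are the basic example. In the holomorphic category such structures strongly constrain a compact manifold. For instance, Dumitrescu \cite{Du1} proved that on a compact K\"ahler manifold with $c_1=0$ every holomorphic structure of affine type is locally homogeneous, and that a rigid one exists only on \'etale quotients of tori.

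Biswas, Cao, Dumitrescu and Guenancia \cite{BCDG} studied what survives without the K\"ahler assumption. They proved a decomposition theorem for Moishezon manifolds and for Fujiki manifolds of dimension at most four. For general compact complex manifolds they obtained the following result. Throughout, manifolds are connected of positive dimension, and $a(X)$ is the algebraic dimension.

\begin{theorem}[{\cite[Theorem D]{BCDG}}]\label{old}
A compact complex manifold $X$ with trivial canonical bundle and a rigid holomorphic geometric structure of affine type has infinite fundamental group if $X$ is Fujiki, if $\dim X\le3$, or if $a(X)\le1$.
\end{theorem}

They conjectured that none of the three extra hypotheses is needed \cite[Remark 5.4]{BCDG}. Biswas and Dumitrescu \cite{BD3} have since confirmed this when $TX$ is semistable for a Gauduchon metric, and when $h^0(TX)=h^0(\Omega^1_X)$. In this paper we determine exactly in which dimensions the conjecture holds.

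\subsection{Rigid structures and fundamental groups}

\begin{bigthm}\label{thmA}
Let $X$ be a compact complex manifold of dimension $n$ with trivial canonical bundle and finite fundamental group. If $X$ carries a rigid holomorphic geometric structure of affine type, then
\[2\ \le\ a(X)\ \le\ \binom{n-a(X)}{2}.\]
In particular $n\ge5$ and $a(X)\le n-3$.
\end{bigthm}

Both inequalities are optimal.

\begin{bigthm}\label{thmB}
Let $m\ge3$ and $d\in\{2,3,\binom m2\}$. There is a simply connected compact complex manifold $X$ with trivial canonical bundle, with $\dim X=d+m$ and $a(X)=d$, which carries a rigid holomorphic geometric structure of affine type. It is the total space of a non-isotrivial holomorphic submersion in complex tori over a projective manifold of dimension $d$.
\end{bigthm}

Thus the conjecture holds in dimension $n$ if and only if $n\le4$, and the hypothesis $a(X)\le1$ in Theorem \ref{old} cannot be relaxed to $a(X)\le2$. The last sentence of Theorem \ref{thmB} also disproves the conjecture on torus fibrations made in \cite[Remark 5.4]{BCDG}.

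\medskip
\noindent{\it A few words on the proofs.}
As in \cite[Theorem 5.1]{BCDG}, the Killing fields fibre $X$ in tori over a base $B$ whose canonical bundle is globally generated. The new point is that $K_B$ is \emph{big}. This comes from the theorem of Campana and P\u aun \cite{CP}, and it makes the period map of the tori generically finite. The space of complex structures on $\R^{2m}$ has the homotopy type of a manifold of real dimension $m(m-1)$, and Theorem \ref{thmA} follows.

For Theorem \ref{thmB} we run this argument backwards. Non-isotrivial families of tori over a compact base go back to Blanchard and Calabi \cite{Bl,Ca}; see also \cite{Cat,Fe}. We twist such a family to kill its fundamental group, as is done for principal torus bundles in \cite{GP}. The rigid structure is then a collection of jet differentials. These are built from differential operators annihilating the periods, in the spirit of Manin's map.

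\subsection{Holomorphic affine connections}

For the most classical rigid structures the conjecture is true.

\begin{bigthm}\label{thmC}
A compact complex manifold with trivial canonical bundle which admits a holomorphic affine connection, or a holomorphic projective connection, has infinite fundamental group.
\end{bigthm}

This was known under the extra hypotheses of Theorem \ref{old} or of \cite{BD1,BD3}, and for the Levi-Civita connection of a holomorphic Riemannian metric \cite{BD2}.

\subsection{Fujiki manifolds}

Among Fujiki manifolds the K\"ahler picture persists in every dimension. We use the terms irreducible Calabi--Yau (ICY) and irreducible holomorphic symplectic (IHS) as in \cite[Definition 3.4]{BCDG}.

\begin{bigthm}\label{thmD}
Let $X$ be a compact Fujiki manifold with $c_1(X)=0\in H^2(X,\R)$.
\begin{enumerate}[label=(\roman*)]
\item A finite \'etale cover of $X$ is a product of a complex torus and of simply connected ICY and IHS manifolds.
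\item A nonzero holomorphic tensor on $X$ vanishes nowhere. Every holomorphic geometric structure of affine type is locally homogeneous on all of $X$.
\item If such a structure is rigid, then $X$ is an \'etale quotient of a torus.
\end{enumerate}
\end{bigthm}

Items (i) and (iii) are obtained by inserting the recent preprints \cite{HX,MZ,GSS} into the proofs of \cite{BCDG}, and we claim no new idea for them. Item (ii) removes the exceptional set in \cite[Corollary B]{BCDG}, which was present even for Moishezon manifolds. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} do not depend on these preprints.

\section{Holomorphic rigid geometric structures}

\subsection{Definitions}

Let $X$ be a complex $n$-fold. Let $R^r(X)\to X$ be its bundle of $r$-frames, whose group $D^r$ consists of the $r$-jets of automorphisms of $(\C^n,0)$. A \emph{natural bundle} is the vector bundle associated with $R^r(X)$ and a finite-dimensional algebraic representation $V$ of $D^r$.

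A geometric structure \emph{of affine type} is a holomorphic equivariant map $\phi$ from $R^r(X)$ to an affine $D^r$-variety. Such a variety embeds equivariantly in some $V$, so $\phi$ is simply a holomorphic section of a natural bundle. Its $s$-jet is a structure $\phi^{(s)}:R^{r+s}(X)\to V^{(s)}$ of affine type. An $(r+s)$-jet of local biholomorphism is \emph{isometric} if it preserves $\phi^{(s)}$. The structure is \emph{rigid} if, for $s$ large, isometric $(r+s)$-jets are determined by their $(r+s-1)$-jets. A \emph{Killing field} is a holomorphic vector field whose flow preserves $\phi$.

\subsection{Results of Nomizu and Gromov}

\begin{theorem}\label{gromov}
Let $\phi$ be a rigid holomorphic geometric structure of affine type on a simply connected compact complex manifold $X$.
\begin{enumerate}[label=(\roman*)]
\item Local Killing fields extend to $X$ \cite{No,Am,Gr}.
\item For $s$ large, over a dense open subset of $X$, the kernel of $d\phi^{(s)}$ is spanned by the lifts of the local Killing fields \cite[\S1.6]{Gr}, \cite{DG,Ben}.
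\item Suppose that the identity component $A$ of $\mathrm{Aut}(X,\phi)$ is abelian and preserves a smooth volume. Then the orbits of $A$ are compact and coincide with those of its maximal compact subgroup \cite[\S3.7]{Gr}, \cite[\S3.5.4]{DG}.
\end{enumerate}
\end{theorem}

\subsection{Two lemmas}

For $r\ge2$, let $N^r_x$ be the group of $r$-jets of automorphisms of $(X,x)$ whose $(r-1)$-jet is the identity. In coordinates centred at $x$, its elements are the jets $\mathrm{id}+\xi$ with $\xi$ homogeneous of degree $r$. It acts on the fibre at $x$ of any natural bundle of order $r$, and it acts trivially on tensors. The following criterion is standard.

\begin{lemma}\label{crit}
Let $\phi$ be a section of a natural bundle of order $r\ge2$. If the stabilizer of $\phi(x)$ in $N^r_x$ is trivial for every $x$, then $\phi$ is rigid.
\end{lemma}

\begin{proof}
Two isometric $(r+s)$-jets with the same $(r+s-1)$-jet differ by an isometric jet $\mathrm{id}+\xi$, with $\xi$ homogeneous of degree $r+s$. For $s=0$ the hypothesis gives $\xi=0$. For $s>0$ and $|\alpha|=s$, this jet changes $\partial^\alpha\phi(x)$ by the infinitesimal action of $\partial^\alpha\xi\in\mathrm{Lie}\,N^r_x$ on $\phi(x)$. So all the $\partial^\alpha\xi$ vanish, and $\xi=0$.
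\end{proof}

\begin{lemma}\label{alg}
Let a compact real torus $\T$ act by biholomorphisms on a compact complex manifold $X$ with $b_1(X)=0$. Assume that the orbits are complex tori. Then every meromorphic function on $X$ is $\T$-invariant.
\end{lemma}

\begin{proof}
Represent a class in $H^2(X,\R)$ by an invariant closed form $\alpha$. For fundamental vector fields $v,w$, the form $i_v\alpha$ is closed. Hence it equals $dh$ with $h$ invariant, and $\alpha(v,w)=w(h)=0$. So every class in $H^2(X,\R)$ restricts to zero on the orbits. A nonzero effective divisor on a complex torus has nonzero class. Therefore the polar divisor of a meromorphic function misses the general orbit, on which the function is then constant.
\end{proof}

\section{Automorphism group and fibration by complex tori}

The next statement sharpens \cite[Theorem 5.1]{BCDG}, and its first two steps follow the proof given there. That theorem asserts that the compact group acts freely. Its proof controls only the identity components of the stabilizers, so we allow $B$ to be an orbifold.

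\begin{theorem}\label{fib}
Let $X$ be a simply connected compact complex $n$-fold with a nowhere vanishing holomorphic $n$-form $\omega$ and a rigid holomorphic structure $\phi$ of affine type. There is a connected abelian complex Lie group $A$ of automorphisms of $(X,\phi,\omega)$, with Lie algebra $\fa$ and maximal compact subgroup $\T$, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item The group $\T$ acts with finite stabilizers. Its orbits are the $A$-orbits, and they are complex tori of some dimension $m$. The quotient $\pi:X\to B=X/\T$ is a complex orbifold of dimension $d=n-m\ge1$. The action is free over an open set $B^\circ$ whose complement is analytic of codimension at least two.
\item The vertical subbundle $E\subset TX$ descends to a locally free quotient $E_B$ of $\fa\otimes\cO_B$, and $K_B\simeq\det E_B$. In particular $K_B$ is globally generated, and $B$ has canonical singularities.
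\item The space $B$ is Moishezon, $d=a(X)$, and $K_B$ is big.
\end{enumerate}
\end{theorem}

\begin{proof}
Enlarge $\phi$ by adjoining $\omega$ and a basis of the global Killing fields of $\phi$. The new structure, still denoted by $\phi$, is rigid and of affine type, and its Killing fields commute. Let $A$ be the identity component of its automorphism group. By Theorem \ref{gromov}(iii), the orbits of $A$ are compact and equal those of $\T$. Being quotient groups of $A$, they are complex tori.

\step{Step 1. The stabilizers in $\T$ are finite.}

Otherwise a circle in $\T$, with generator $v\in\fa$, fixes a point $x$. Linearize it near $x$, and choose $x'\ne x$ close to $x$ on an eigenline of nonzero weight. The complex flow of $v$ moves $x'$ arbitrarily close to $x$. Since $Ax'$ is compact, $x'\in Ax$. As $A$ is abelian, $v$ vanishes on $Ax$, whereas $v(x')\neq0$. This is a contradiction.

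Consequently the image $E$ of $\fa\otimes\cO_X\to TX$ is a subbundle, say of rank $m$. With $\ft=\mathrm{Lie}\,\T$, the evaluation $\ft\to E_x$ is an $\R$-linear isomorphism for every $x$. We have $d\ge1$, since $X$ is not a torus.

\step{Step 2. The base and its canonical bundle.}

By the slice theorem, $B$ is locally the quotient of a holomorphic transversal at $x$ by the stabilizer $\T_x$. This finite group acts faithfully on $T_xX$, fixes $E_x$ pointwise and preserves $\omega$. So it embeds in $\mathrm{SL}(T_xX/E_x)$ and contains no pseudo-reflection. This proves (i), and shows that $B$ has Gorenstein quotient singularities, which are canonical.

Put $F_x=\{v\in\fa\mid v(x)=0\}$. This subspace depends only on $\pi(x)$, so $E=\fa/F$ descends to a bundle $E_B$. Contraction with $\omega$ identifies $\det E_B$ with $K_B$ over $B^\circ$, hence everywhere. This proves (ii).

\step{Step 3. Invariant functions as ratios of sections.}

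Here we refine Dumitrescu's argument from \cite{Du1,Du2}. Choose $s$ as in Theorem \ref{gromov}(ii), and put $D=D^{r+s}$. Let $Y\subset V^{(s)}$ be the Zariski closure of the image of $\phi^{(s)}$. It is an irreducible affine $D$-variety. Elements of $\C(Y)^D$ define $A$-invariant meromorphic functions on $X$.

By Rosenlicht's theorem, at a general point of $Y$ the common kernel of the differentials of the elements of $\C(Y)^D$ is the tangent space to the $D$-orbit. By Theorem \ref{gromov}(i) and (ii), the common kernel at a general point $x\in X$ is therefore $E_x$. So we can choose $f_1,\dots,f_d\in\C(Y)^D$ with independent differentials on $X$. Put $f_0=1$.

Take $P_0\in\C[Y]\setminus\{0\}$ such that all the $f_iP_0$ are regular. Let $M\subset\C[Y]$ be the finite-dimensional $D$-module generated by $P_0$. The $f_i$ are invariant, so $f_iM\subset\C[Y]$. Define equivariant maps
\[\tau_i:R^{r+s}(X)\longrightarrow M^*,\qquad \tau_i(u)(P)=(f_iP)\big(\phi^{(s)}(u)\big).\]
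These are $A$-invariant holomorphic sections of a natural bundle, and
\begin{equation}\label{ratio}
\tau_0\ne0,\qquad \tau_i=f_i\tau_0 .
\end{equation}

\step{Step 4. Reduction to tensors on $B$.}

Suppose that a bundle with sections satisfying \eqref{ratio} is filtered by $A$-invariant subbundles. The smallest term containing $\tau_0$ contains every $\tau_i$. Projecting to the corresponding graded piece preserves \eqref{ratio} and the invariance. We apply this observation twice.

First filter $M^*$ with irreducible quotients. These are representations of $\mathrm{GL}_n$. Since $\omega$ trivializes $K_X$ invariantly, the associated bundles embed equivariantly in tensor powers of $\Omega^1_X$.

Next put $N=TX/E$, and use the sequence $0\to N^*\to\Omega^1_X\to E^*\to0$. We obtain sections of some $(N^*)^{\otimes k}\otimes(E^*)^{\otimes l}$. Now $E^*\subset\fa^*\otimes\cO_X$, and $A$ acts trivially on $\fa^*$. Taking a component on which $\tau_0$ is nonzero, we get invariant sections of $(N^*)^{\otimes k}$. They descend to sections $\sigma_i=f_i\sigma_0$ of $(\Omega^1_{B^\circ})^{\otimes k}$, with $\sigma_0\neq 0$. Here $k\ge1$, because $f_1$ is not constant.

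\step{Step 5. $K_B$ is big.}

The $f_i$ descend to $B$, which is therefore Moishezon. Lemma \ref{alg} gives $a(X)=d$.

Let $\widetilde B\to B$ be a resolution with $\widetilde B$ projective. By (ii), $K_{\widetilde B}$ is effective. The $\sigma_i$ are sections of a reflexive sheaf on $B$. So they lift to meromorphic sections of $(\Omega^1_{\widetilde B})^{\otimes k}$ with poles bounded by an effective exceptional divisor $G$. Let $L$ be the saturated invertible subsheaf that they span. Then $L+G$ is big, since the ratios $f_i$ are algebraically independent.

On a projective manifold with pseudoeffective canonical bundle, every torsion-free quotient of a tensor power of the cotangent bundle has pseudoeffective determinant \cite[Theorems 1.2 and 1.3]{CP}. Hence $cK_{\widetilde B}-L$ is pseudoeffective, where $c=kd^{k-1}$. So $cK_{\widetilde B}+G$ is big. Sections of its multiples push forward to pluricanonical forms on $B$. Thus $K_B$ is big.
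\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Passing to the universal cover does not change $a(X)$, so we may apply Theorem \ref{fib}. The space $B$ is simply connected, because $\T$ is connected. If $d=1$ then $B=\PP^1$, whose canonical bundle is not globally generated. So $d\ge2$.

The isomorphisms $\ft\to(E_B)_b$ define a continuous map from $B$ to the space $\mathrm{GL}_{2m}(\R)/\mathrm{GL}_m(\C)$ of complex structures on $\ft$. The bundle $E_B$ is the pull-back of the tautological complex bundle. This space retracts onto $\mathrm O(2m)/\mathrm U(m)$, which has real dimension $m(m-1)$. On the other hand $c_1(E_B)^d=K_B^d>0$, as $K_B$ is big and globally generated. Hence $2d\le m(m-1)$. With $d\ge2$, this forces $m\ge3$.
\end{proof}

\section{Simply connected examples}

\subsection{A general construction}

\begin{proposition}\label{constr}
Let $B$ be a simply connected projective manifold of dimension $d$, endowed with the following data.
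\begin{enumerate}[label=(\alph*)]
\item A holomorphic subbundle $F\subset\C^{2m}\otimes\cO_B$ of rank $m$, with $F_b\cap\R^{2m}=0$ for all $b$, whose quotient $E$ satisfies $\det E\simeq K_B$.
\item A holomorphic map $B\to(\PP^1)^{2m}$ which is surjective on $\pi_2$.
\item An ample line bundle $L$ such that for every $b\in B$ some morphism $L\to(\Omega^1_B)^{\otimes k}$, with $k\ge0$, is nonzero at $b$.
\end{enumerate}
Then there is a holomorphic submersion $\pi:X\to B$, with fibres the tori $E_b/\Z^{2m}$, such that $X$ is compact and simply connected, $K_X$ is trivial, $a(X)=d$, and $X$ carries a rigid holomorphic geometric structure of affine type.
\end{proposition}

\begin{proof}
We construct $X$, then local rigid structures, and then a global one.

\step{Step 1. The manifold $X$.}

Let $P\to B$ be the pull-back of $(\C^2\setminus0)^{2m}\to(\PP^1)^{2m}$. It is a principal bundle under $(\C^*)^{2m}=\C^{2m}/\Z^{2m}$. Let $X$ be the fibrewise quotient, with fibres $P_b/F_b$.

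Concretely, take a small coordinate ball $U\subset B$, and trivialize $P$ and $E$ over it. Each $\lambda\in\Z^{2m}$ gives a holomorphic map $s_\lambda:U\to\C^m$, namely its image in $E$. Then
\begin{equation}\label{chart}
\pi^{-1}(U)=(U\times\C^m)/\Z^{2m},\qquad \lambda\cdot(b,y)=(b,\,y+s_\lambda(b)).
\end{equation}
By (a), the vectors $s_\lambda(b)$ form a lattice. The charts are glued by translations by local holomorphic sections of $E$. So $X$ is a compact complex manifold, $T_{X/B}=\pi^*E$, and $K_X=\pi^*(K_B\otimes\det E^{-1})$ is trivial.

The pull-back of $(S^3)^{2m}$ is a principal $\R^{2m}/\Z^{2m}$-subbundle of $P$. By (a), it maps diffeomorphically onto $X$. In its homotopy sequence $\pi_2(B)\to\Z^{2m}\to\pi_1(X)\to1$, the first arrow is onto by (b). So $X$ is simply connected, and $a(X)=d$ by Lemma \ref{alg}.

\step{Step 2. Local jet differentials.}

Consider the $r$-jets of germs $\gamma:(\C^d,0)\to(X,x)$, and give the derivative $\partial^\beta\gamma(0)$ the weight $|\beta|$. The polynomials of weight at most $w$ on this jet space form the fibre at $x$ of a natural bundle $\cJ$ of order $r$. We claim that, for suitable $r\ge2$ and $w$, the manifold $B$ is covered by open sets $U$ with the following property:
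\begin{quote}
$(\dagger)$\quad for $x\in\pi^{-1}(U)$, only the identity of $N^r_x$ fixes the values at $x$ of all the sections of $\cJ$ over $\pi^{-1}(U)$.
\end{quote}

In a chart \eqref{chart}, let $W\subset\cO(U)$ be the finite-dimensional space spanned by $1$ and the components of the $s_\lambda$. After shrinking $U$, there is an $r\ge2$ such that every element of $W$ is determined by its $(r-1)$-jet at any point of $U$. Finitely many such balls cover $B$, so we can take the same $r$ for all of them. The bundle map $W\otimes\cO_U\to J^{r-1}\cO_U$ then has a holomorphic left inverse. Hence, for each multi-index $\alpha$ with $|\alpha|=r$, there is a holomorphic operator
\[P_\alpha=\partial_b^\alpha+\sum_{|\beta|<r}c_{\alpha\beta}(b)\,\partial_b^\beta\]
which annihilates $W$. It has no term of order zero, because $1\in W$.

Write $\gamma(t)=(b(t),y(t))$ and $\Delta=\det(\partial b/\partial t)(0)$. If $\Delta\ne0$, then $\gamma$ parametrizes a graph $y=\sigma(b)$. Put
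\[Q_{\alpha,i}(\gamma)=\Delta^{2r}\,(P_\alpha\sigma_i)(b(0)),\qquad 1\le i\le m.\]
By the chain rule and Cramer's rule, $\Delta^{2|\beta|-1}\partial_b^\beta\sigma$ is a polynomial in the derivatives of $\gamma$ of orders $1$ to $|\beta|$. So $Q_{\alpha,i}$ is polynomial in the jet of $\gamma$, with coefficients in $\cO(U)$. It is unchanged when $\sigma$ is replaced by $\sigma+s_\lambda$, because $P_\alpha W=0$. Therefore, for $w$ large, $Q_{\alpha,i}$ is a section of $\cJ$ over $\pi^{-1}(U)$. So are the functions $\gamma\mapsto\partial_t^\alpha b_j(0)$.

Suppose that $\mathrm{id}+\xi\in N^r_x$ fixes the values at $x$ of these sections. Write $\xi=(\xi^b,\xi^y)$ in the coordinates $(b,y)$ centred at $x$. For a linear map $\ell:\C^d\to\C^m$, the jet $\mathrm{id}+\xi$ sends the germ $t\mapsto(t,\ell t)$ to
\[t\longmapsto\big(t+\xi^b(t,\ell t),\ \ell t+\xi^y(t,\ell t)\big).\]
The points $(t,\ell t)$ are dense in $\C^{d+m}$. So the invariance of the $\partial_t^\alpha b_j(0)$ gives $\xi^b=0$. Then $Q_{\alpha,i}$ changes by $\partial_t^\alpha\big(\xi^y_i(t,\ell t)\big)$, and hence $\xi^y=0$. This proves $(\dagger)$.

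\step{Step 3. Globalization.}

The sheaf $\pi_*\cJ$ is coherent by Grauert's theorem. Choose $j\ge 1$ such that $\pi_*\cJ\otimes L^j$ is globally generated, and let $\psi_1,\dots,\psi_p$ be a basis of $H^0(X,\cJ\otimes\pi^*L^j)$. By (c) and compactness, there are finitely many morphisms $\epsilon_h:L\to(\Omega^1_B)^{\otimes k_h}$ without common zero. They give sections
\[\phi_{i,h}=(\mathrm{id}\otimes\pi^*\epsilon_h^{\otimes j})(\psi_i)\in H^0\big(X,\cJ\otimes(\Omega^1_X)^{\otimes jk_h}\big).\]
The collection $\phi=(\phi_{i,h})$ is a geometric structure of affine type and of order $r$.

Fix $x\in\pi^{-1}(U)$, and choose $h$ with $\epsilon_h(\pi(x))\ne0$. By global generation, the span of the $\phi_{i,h}(x)$ contains $Q(x)\otimes e$ for every $Q\in H^0(\pi^{-1}(U),\cJ)$, where $e$ is a fixed nonzero tensor. The group $N^r_x$ fixes $e$. So by $(\dagger)$ the stabilizer of $\phi(x)$ in $N^r_x$ is trivial, and $\phi$ is rigid by Lemma \ref{crit}.
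\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Let $S_m$ be the spinor variety, that is, one component of the variety of $m$-planes in $\C^{2m}$ that are isotropic for $\sum x_i^2$. Such planes contain no nonzero real vector. The variety $S_m$ is simply connected of dimension $\binom m2$. It has a very ample class $H$ such that
\[\det E_m=2H,\qquad K_{S_m}=-(2m-2)H,\]
where $F_m$ is the tautological subbundle and $E_m$ is the quotient bundle. For $m=3$ we have $(S_3,H)=(\PP^3,\cO(1))$. Let $h_i$ be the class of $\cO(1)$ on the $i$-th factor of $(\PP^1)^{2m}$, and put $h=\sum h_i$.

We produce the data of Proposition \ref{constr} in each case.

\step{Case $d\in\{2,3\}$.}

Let $B\subset(\PP^1)^{2m}$ be the intersection of $2m-d$ general members of $|2h|$. By the Lefschetz theorem, $B$ is simply connected and (b) holds. We have $K_B=2M$, where $M=(2m-d-1)h$ is very ample. So (c) holds with $L=K_B$ and $k=d$.

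Since $d\le3$, four general sections of $M$ define a morphism $f:B\to\PP^3=S_3$. Let $F$ be the direct sum of $f^*F_3$ and of a constant $(m-3)$-plane in $\C^{2m-6}$ containing no nonzero real vector. Then $\det E=f^*\cO(2)=K_B$, which is (a).

\step{Case $d=\binom m2$.}

Let $B\subset S_m\times(\PP^1)^{2m}$ be defined by $2m$ general equations $q_i\in|H+2h_i|$. Thus $q_i$ is a binary quadratic form on the $i$-th factor, whose three coefficients are sections of $H$. By Bertini's theorem $B$ is smooth of dimension $d$, and
\[K_B=-(2m-2)H-2h+2mH+2h=2H.\]
If $\nu:B\to S_m$ is the projection, then $F=\nu^*F_m$ satisfies (a).

For (b), impose the equations one at a time. This gives manifolds $B_0=S_m$ and $B_i\subset B_{i-1}\times\PP^1$, with $B_{2m}=B$. The fibres of $B_{i-1}\to S_m$ have dimension at least $k$ only over a locus of codimension at least $3k$. Hence $B_{i-1}\times\PP^1\to S_m\times\PP^1$ is semismall, and $B_i$ is the preimage of a general very ample divisor. The Lefschetz theorem for such maps \cite[Part II, \S1.1]{GM} says that the inclusion $B_i\subset B_{i-1}\times\PP^1$ induces isomorphisms on $\pi_k$ for $k<d$. Since $d\ge3$, it follows that $B$ is simply connected and that (b) holds.

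We check (c) with $L=H+h$. Fix $b\in B$, put $z=\nu(b)$, and let $I$ be the set of indices $i$ such that the three coefficients of $q_i$ vanish at $z$. The equations $q_i$ with $i\notin I$ define a smooth variety which is finite over a neighbourhood of $z$. By Bertini's theorem, the other $3|I|$ coefficients are part of a local coordinate system on it above $z$. So the connected component of $\nu^{-1}(z)$ through $b$ has a neighbourhood $\Omega$ isomorphic to a neighbourhood of $(\PP^1)^I\times\{0\}$ in $C^I\times\C^{d-3|I|}$, where
\[C=\{(q,y)\in\C^3\times\PP^1\mid q(y)=0\}.\]
We may assume that $H$, $K_B$ and the $h_i$ with $i\notin I$ are trivial on $\Omega$.

The threefold $C$ is the total space of $\cO_{\PP^1}(-1)^{\oplus2}$. It is thus the quotient of $(\C^2\setminus0)\times\C^2$ by $\C^*$ acting with weights $(1,1,-1,-1)$. The vector fields $\partial/\partial y_0$ and $\partial/\partial y_1$ on the first factor give two morphisms $\cO(1)\to TC$. They have no common zero, since they generate $T\PP^1$ after projection. Taking a tensor product over $I$, we get a morphism $L\to(TB)^{\otimes|I|}$ on $\Omega$ which is nonzero at $b$.

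On $\Omega$ we have $TB\simeq\Omega_B^{d-1}\subset(\Omega^1_B)^{\otimes(d-1)}$. Extending by zero near the other components of $\nu^{-1}(z)$, we obtain a germ at $z$ of $\nu_*\big((\Omega^1_B)^{\otimes k}\otimes L^{-1}\big)$, with $k=(d-1)|I|$, which is nonzero at $b$. This coherent sheaf becomes globally generated after twisting by $2jH$ with $j$ large. So there is a global morphism
\[L\longrightarrow(\Omega^1_B)^{\otimes k}\otimes K_B^{j}\subset(\Omega^1_B)^{\otimes(k+jd)}\]
which is nonzero at $b$. This proves (c).

\medskip
In both cases $\det E$ is nontrivial, so $b\mapsto F_b$ is not constant. Its image is then uncountable, and cannot lie in one $\mathrm{GL}_{2m}(\Z)$-orbit. Hence $\pi$ is not isotrivial. \qed

\section{Holomorphic affine connections}

In this section we prove Theorem \ref{thmC}. When $K_X$ is trivial, a projective connection is represented by an affine connection \cite[Proposition 5.3(i)]{BCDG}. After symmetrizing and passing to the universal cover, it suffices to rule out a torsion-free holomorphic connection $\nabla$ on a simply connected $X$. Apply Theorem \ref{fib} to $\phi=\nabla$. We keep the notation $A,\T,E,F_x,N$ of its proof.

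For $v\in\fa$, put $\mu_v=\nabla v$. This is an $A$-invariant endomorphism of $TX$. Since $\nabla$ is torsion-free and $\fa$ is abelian,
\[\mu_v=\nabla_v-\mathcal L_v,\qquad \nabla_wv=\nabla_vw\quad(v,w\in\fa),\]
where $\mathcal L$ is the Lie derivative. If $v\in F_x$, then $\mu_v(x)$ is the ordinary derivative of the section $v$ of $E$ at its zero $x$. Consequently
\begin{equation}\label{isot}
\mu_v(T_xX)\subset E_x,\qquad \mu_v(E_x)=0,\qquad [\mu_v,\mu_w](x)=0
\end{equation}
for $v\in F_x$ and $w\in\fa$. The last identity is $\mathcal L_v\mu_w=0$ evaluated at $x$.

\step{Step 1. Consequences of polystability.}

Let $\nu:B\to\overline B$ be the Stein factorization of the morphism defined by $|K_B|$. It is bimeromorphic and crepant, so $\overline B$ is projective with canonical singularities and ample canonical bundle. Let $X^\circ$ be the preimage in $X$ of a smooth open subset of $\overline B$, with complement of codimension at least two, over which $\nu$ is an isomorphism and $\T$ acts freely. Invariant sections of tensor powers of $N$ and $N^*$ descend to reflexive tensors on $\overline B$.

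By Guenancia's theorem \cite[Theorem A]{Gu}, the tangent sheaf of a projective variety with canonical singularities and ample canonical bundle is polystable with respect to that bundle. Its slope is negative. A nonzero morphism between stable reflexive sheaves of equal slope is an isomorphism. We deduce:
\begin{enumerate}[label=(P\arabic*)]
\item $N$ has no nonzero invariant section;
\item an invariant endomorphism of $N$ which vanishes at a point of $X^\circ$ is zero;
\item a nonzero invariant direct summand of $N$ has negative degree with respect to $K_B$.
\end{enumerate}
Moreover,
\begin{enumerate}[label=(P\arabic*),resume]
\item $N^*$ has no nonzero invariant section.
\end{enumerate}
Indeed, such a section gives a reflexive $1$-form on $\overline B$. This form extends to a projective resolution \cite[Theorem 1.4]{GKKP}, so it is closed. A closed holomorphic $1$-form on the simply connected compact manifold $X$ is zero.

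\step{Step 2. A parallel subbundle.}

By (P1), $\nabla_wv$ is a section of $E$ for all $v,w\in\fa$. So every $\mu_v$ preserves $E$ and acts on $N$.

Let $\fa_0\subset\fa$ be the span of the spaces $F_x$ for $x\in X^\circ$. By continuity it contains every $F_x$. Let $E_0=\fa_0/F\subset E$. The quotient $E/E_0=(\fa/\fa_0)\otimes\cO_X$ is equivariantly trivial.

We claim that $\nabla$ preserves $E_0$. Take $v\in F_x$ with $x\in X^\circ$. By \eqref{isot} and (P2), $\mu_v$ acts as zero on $N$, so $\nabla v$ takes values in $E$. For $\ell\in(\fa/\fa_0)^*$, consider the invariant holomorphic $1$-form $\alpha=\ell(\nabla v)$. For $w\in\fa$ the function $\alpha(w)$ is constant, and it vanishes at $x$ by \eqref{isot}. So $\alpha$ is a section of $N^*$, and $\alpha=0$ by (P4). Thus $\nabla v$ takes values in $E_0$. These fields $v$ generate $E_0$, which proves the claim.

It follows that every $\mu_w$ preserves $E_0$ as well, since $\mu_w(v)=\nabla_wv$ for $v\in\fa$.

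\step{Step 3. A degree formula.}

Let $\eta\in c_1(K_B)$ be the pull-back of the Fubini--Study form. An $A$-equivariant vector bundle $G$ on $X$ descends to a smooth orbibundle on $B$. Put $\deg G=\int_Bc_1(G)\wedge\eta^{d-1}$. This is a real number, it is additive in exact sequences, and it is the degree that appears in (P3).

Let $\theta$ be a $\ft$-valued connection form for $X\to B$. Its curvature $d\theta$ is a form on $B$. Define
\[w_0=-\frac{\sqrt{-1}}{2\pi}\int_Bd\theta\wedge\eta^{d-1}\ \in\ \fa .\]
We claim that, if $G$ has an $A$-invariant holomorphic connection $D$, then
\begin{equation}\label{deg}
\deg G=\operatorname{tr}\,(D_{w_0}-\mathcal L_{w_0}).
\end{equation}

This is a case of equivariant Chern--Weil theory. The holomorphic function $\lambda(w)=\operatorname{tr}(D_w-\mathcal L_w)$ is constant, and it is $\C$-linear in $w\in\fa$. On $\det G$, the connection $D-\lambda(\theta)$ is $\T$-invariant and agrees with $\mathcal L$ along the orbits. So it descends to $B$. Its curvature is $\Theta-\lambda(d\theta)$, where $\Theta$ is a holomorphic $2$-form. As $\Theta\wedge\eta^{d-1}=0$ for reasons of type, \eqref{deg} follows.

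\step{Step 4. The eigenbundles of $\mu_{w_0}$.}

The characteristic polynomial of $\mu=\mu_{w_0}$ is constant. Let $G$ be one of $TX$, $E$, $E_0$ or a quotient of two of them. Write $G_t$ for the generalized eigenbundle of $\mu$ on $G$ with eigenvalue $t$, and $p_t$ for the projector onto it. These are $A$-invariant.

For $G=E_0$ and $G=TX/E_0$, the connection $p_t\circ\nabla$ on $G_t$ is invariant. So \eqref{deg} gives
\[\deg G_t=t\cdot\operatorname{rank}G_t .\]
We have $\deg E_0=\deg E=K_B^d>0$. Hence there is a $t$ with $\deg(E_0)_t>0$, and this $t$ is real and positive.

The bundle $(E/E_0)_t$ is equivariantly trivial. Therefore
\[\deg N_t=\deg(TX/E_0)_t=t\cdot\operatorname{rank}(TX/E_0)_t\ge0,\]
and (P3) forces $N_t=0$. Thus $S=(TX)_t$ is contained in $E$, and
\begin{equation}\label{pos}
\deg S=\deg E_t=\deg(E_0)_t>0 .
\end{equation}

\step{Step 5. The contradiction.}

Let $v\in F_x$. By \eqref{isot}, $\mu_v(x)$ commutes with $p_t$ and annihilates $S_x\subset E_x$. Hence
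\begin{equation}\label{kill}
p_t\circ\mu_v(x)=0 .
\end{equation}
Write a local section of $S$ as $e=\sum f_iv_i$, with $v_i\in\fa$ and $f_i$ holomorphic. Put
\[De=\sum df_i\otimes p_t(v_i).\]
This is well defined. Indeed, if $\sum f_iv_i=0$, then $v=\sum f_i(x)v_i$ lies in $F_x$. Differentiating the relation gives $\sum df_i\otimes v_i=-\mu_v$ at $x$, and $p_t$ annihilates this by \eqref{kill}.

So $D$ is an $A$-invariant holomorphic connection on $S$. For $w\in\fa$, the section $\mathcal L_we=\sum w(f_i)v_i$ lies in $S$. Hence $D_we=p_t(\mathcal L_we)=\mathcal L_we$. Now \eqref{deg} gives $\deg S=0$, contradicting \eqref{pos}. Theorem \ref{thmC} is proved. \qed

\section{Fujiki manifolds with vanishing first Chern class}

\begin{proof}[Proof of Theorem \ref{thmD}]
Building on the work of Hacon and Xie \cite{HX}, Matsumura and Zhong \cite[Theorems 6.1 and 6.3]{MZ} proved the following. A compact K\"ahler manifold whose canonical class is pseudoeffective of numerical dimension zero is bimeromorphic, by the MMP, to a compact K\"ahler space with terminal singularities and nef canonical class.

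The hypothesis ``Moishezon or of dimension at most four'' enters the proof of \cite[Theorem 3.8]{BCDG} only to provide such a model $X_{\min}$ for a K\"ahler modification of $X$. This is pointed out in \cite[\S1.1]{BCDG}. That proof therefore applies to $X$. It yields the product decomposition. It also yields a K\"ahler metric on a Zariski open set $U\subset X$, with complement of codimension at least two, for which every holomorphic tensor on $X$ is parallel.

Each ICY or IHS factor has the same fundamental group as its minimal model; see the proof of \cite[Corollary 3.9]{BCDG}. The fundamental group of a compact klt K\"ahler Calabi--Yau space is virtually abelian, by \cite{GSS}, which builds on \cite{FGSW}. Finite \'etale covers of these factors have $b_1=0$, so their fundamental groups are finite. Passing to their universal covers gives (i). Item (iii) follows from the decomposition by \cite[Theorem 4.1(ii) and Remark 4.2]{BCDG}.

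For (ii), let $\sigma\neq0$ be a holomorphic tensor on $X$. Its metric dual $\sigma^\dagger=\langle\,\cdot\,,\sigma\rangle$ is a parallel section of the dual tensor bundle over $U$. So $\sigma^\dagger$ is holomorphic, and it extends to $X$ by Hartogs' theorem. The holomorphic function $\sigma^\dagger(\sigma)$ on $X$ equals the positive constant $|\sigma|^2$ on $U$. Hence $\sigma$ vanishes nowhere on $X$. On a manifold where no nonzero holomorphic tensor vanishes at a point, every structure of affine type is locally homogeneous \cite[Lemma 3.2]{Du1}.
\end{proof}

\begin{remark}
Two questions remain open here. First, Theorems \ref{thmA} and \ref{thmB} determine the possible pairs $(\dim X,a(X))$ when $a(X)\le3$, and in particular when $\dim X\le7$. We do not know whether every value $3<d<\binom m2$ occurs. Second, we do not know whether Theorem \ref{thmC} holds for affine connections without the assumption on $K_X$. This is known in algebraic dimension zero \cite{BDM}.
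\end{remark}

\end{document}
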